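\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{teor}{Theorem}[section]
\newtheorem{lem}[teor]{Lemma}
\newtheorem{rem}[teor]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\EE}{{\sf E}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\reg}{{\rm reg}}
\newcommand{\sing}{{\rm sing}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\diag}{{\rm diag}}
\newcommand{\rmd}{{\rm d}}

\begin{document}

\title{On the transition to chaos in random neural networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Lyapunov exponents of the discrete-time random neural network with independent Gaussian couplings and noisy input, when time tends to infinity first and the number of neurons afterwards. For every coupling strength and every positive noise level, the largest exponent converges to the value predicted by Molgedey, Schuchhardt and Schuster in 1992. The empirical distribution of all exponents converges to an explicit law, and a positive fraction of them is positive precisely when a de Almeida--Thouless type condition fails. We also prove that mean-field theory describes the stationary state, without a weak coupling assumption. The proofs adapt the analysis of the TAP Hessian by Gufler, Schertzer and Schmidt, which combines Bolthausen's conditioning with free convolution.
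\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
We consider a network of $N$ neurons with random asymmetric couplings. Its state $x_t\in\R^N$ evolves by
\begin{equation}\label{e:model}
x_{t+1}=J\phi(x_t)+\sigma\xi_{t+1},\qquad \phi=\tanh,
\end{equation}
where $\phi$ acts coordinatewise. The matrix $J$ does not depend on time and has i.i.d.\ centered Gaussian entries of variance $g^2/N$. The inputs $\xi_t$ are standard Gaussian vectors, independent of each other and of $J$. The gain $g>0$ and the noise level $\sigma>0$ are fixed.

Given $J$, the Markov chain \eqref{e:model} satisfies Doeblin's condition and has a unique stationary law $\pi_J$. Infinitesimal perturbations of a trajectory are transported by
\begin{equation}
M_T=JD_T\cdots JD_1,\qquad D_t=\diag\big(\phi'(x_t)\big).
\end{equation}
Let ${\sf s}_1\ge\dots\ge{\sf s}_N$ denote singular values. By the subadditive ergodic theorem, the Lyapunov exponents
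\begin{equation}\label{e:lyap}
\lambda_k(J)=\lim_{T\to\infty}\frac1T\log {\sf s}_k(M_T),\qquad k=1,\dots,N,
\end{equation}
exist almost surely. They depend on neither the initial state nor the input. The network is called chaotic if $\lambda_1(J)>0$.

Sompolinsky, Crisanti and Sommers \cite{SCS} predicted, for a noiseless network in continuous time, that chaos sets in at $g=1$. The prediction for \eqref{e:model} is due to Molgedey, Schuchhardt and Schuster \cite{MSS}. Throughout, $Z$ is a standard Gaussian with expectation $\EE$. Let $q$ and $K$ solve
\begin{equation}\label{e:q}
q=\EE\tanh^2(\sqrt KZ),\qquad K=\sigma^2+g^2q.
\end{equation}
The solution is unique because $K\mapsto K^{-1}\EE\tanh^2(\sqrt KZ)$ is decreasing. Put
\begin{equation}
Y=\frac{g^2}{\cosh^4(\sqrt KZ)},\qquad \chi=\EE Y.
\end{equation}
The prediction is that $\lambda_1(J)\to\frac12\log\chi$, so that chaos occurs exactly when
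\begin{equation}\label{e:AT}
g^2\,\EE\frac1{\cosh^4(\sqrt KZ)}\le1
\end{equation}
fails. Criteria of this kind are used to locate the ``edge of chaos'' in reservoir computing \cite{WG}. Simulations and mean-field arguments also indicate that the chaos is extensive, meaning that the number of positive exponents is proportional to $N$ \cite{CP,EWA}.

The mean-field derivations send $N\to\infty$ at a fixed time, and the rigorous results that we know of do the same. The mean-field limit on bounded time intervals was proved by Moynot and Samuelides \cite{MoS}, following Ben Arous and Guionnet \cite{BG}. For the singular values of the Jacobian after a bounded number of layers or steps, see \cite{PSG,Pastur,Yang}. The exponents \eqref{e:lyap} require the opposite order of limits. In that order, the bound $\lambda_1\le\log\|J\|$ excludes chaos for $g<1/2$, and the exponents are known for products of independent Gaussian matrices \cite{Newman}. Positive exponents have been established for some other randomly forced systems \cite{BXY,BBP}. We are not aware of a proof that large networks \eqref{e:model} are chaotic for any value of $(g,\sigma)$.

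The first obstacle to exchanging the limits is that $\pi_J$ might be carried by attractors that are reached only after an exponentially long time. Mean-field theory would not see them. Our first result rules this out. We write $\cL(x)=N^{-1}\sum_i\delta_{x_i}$, and $d$ for the bounded Lipschitz metric, defined by the $1$-Lipschitz test functions with values in $[-1,1]$.

\begin{teor}\label{t:stat}
Let $g,\sigma>0$, and let $x$ have law $\pi_J$ given $J$. Then $d(\cL(x),\cN(0,K))\to0$ in probability as $N\to\infty$.
\end{teor}

The proof is given in Section~\ref{s:stat}.

Condition \eqref{e:AT} has the form of the de Almeida--Thouless (AT) condition, which delimits the replica symmetric phase of the Sherrington--Kirkpatrick model \cite{AT,Lopatto}. This analogy was pointed out by Cessac \cite{Cessac}. Gufler, Schertzer and Schmidt \cite{GSS} gave the AT condition a spectral meaning. They condition on Bolthausen's iteration \cite{B1,B2}, which reveals only a finite-rank part of the disorder. The limiting spectrum of the TAP Hessian is then a free convolution, whose edge reaches zero on the AT line. We apply this idea to the iteration \eqref{e:model}, with the Jacobian in place of the Hessian and with multiplicative free convolution.

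For $s\in[0,1)$, let $\ell(s)$ be the unique real solution of
\begin{equation}\label{e:ell}
\EE\frac{Y}{e^{2\ell(s)}+sY}=1.
\end{equation}
The function $\ell$ is continuous and strictly decreasing, and $\ell(0)=\frac12\log\chi$.

\begin{teor}\label{t:bulk}
For all $g,\sigma>0$ and $s\in(0,1)$, we have $\lambda_{\lceil sN\rceil}(J)\to\ell(s)$ in probability as $N\to\infty$. Moreover, in probability,
\begin{equation}\label{e:entropy}
\frac1N\sum_{k=1}^N\max\{\lambda_k(J),0\}\longrightarrow\frac12\max_{s\ge0}\big\{\EE\log(1+sY)-s\big\}.
\end{equation}
This limit and the limiting fraction of positive exponents are positive if and only if \eqref{e:AT} fails.
\end{teor}

Here the second obstacle appears: singular values at a fixed time bound the sums $\lambda_1+\dots+\lambda_k$ only from above. In Section~\ref{s:bulk} we use the noise to prove a matching lower bound. The facts on random matrices and free convolution that we need are collected in Section~\ref{s:Ginibre}.

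Theorem~\ref{t:bulk} leaves room for $o(N)$ outlying exponents above $\ell(0)$, and a single one could make the network chaotic. There are none.

\begin{teor}\label{t:top}
For all $g,\sigma>0$,
\[
\lim_{N\to\infty}\lambda_1(J)=\frac12\log\Big(g^2\,\EE\frac1{\cosh^4(\sqrt KZ)}\Big)\quad\text{in probability.}
\]
\end{teor}

This is the prediction of \cite{MSS}, and it is proved in Section~\ref{s:top}. Theorems~\ref{t:stat} and~\ref{t:top} both rest on a version of Bolthausen's conditioning, developed in Section~\ref{s:cond}, in which the starting point may depend on $J$. This dependence costs a bounded amount of entropy per neuron, however long the iteration runs. The use of limit objects and entropy inequalities for vectors that depend on a random matrix is in the spirit of Backhausz and Szegedy \cite{BS}.

\begin{rem}\rm
The threshold $g=1$ is recovered for small noise. If $g\le1$, then $\chi<1$ for every $\sigma>0$. If $g>1$, then $K$ decreases as $\sigma\downarrow0$ to the positive solution of $K=g^2\EE\phi(\sqrt KZ)^2$. There $\chi>1$, because the Gaussian Poincar\'e inequality is strict for the nonlinear function $\phi$. So every $g>1$ gives extensive chaos for all sufficiently small $\sigma>0$. Our proofs do not cover $\sigma=0$ or the continuous-time model of \cite{SCS}.
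\end{rem}

\section{Conditioning along the iteration}\label{s:cond}
On $\R^N$ we use $\langle x,y\rangle=N^{-1}\sum_ix_iy_i$ and the corresponding norm $\|\cdot\|$. For matrices, $\|\cdot\|$ is the operator norm. Constants $C,c>0$ depend only on $g$ and $\sigma$ unless indicated otherwise. All $N$ are realized on one probability space, with the matrices $\sqrt NJ$ as corners of an infinite array. The event $\cA=\{\|J\|\le3g\}$ fails with exponentially small probability. From now on the chain is stationary, so $x_1$ has law $\pi_J$ given $J$.

Let $p_J(x,y)$ be the transition density of \eqref{e:model}, and let $p_*$ be the density of $\cN(0,2\sigma^2)^{\otimes N}$. On $\cA$, completing the square gives
\begin{equation}\label{e:dom}
p_J(x,y)\le2^{N/2}e^{N\|J\phi(x)\|^2/(2\sigma^2)}p_*(y)\le e^{CN}p_*(y).
\end{equation}
The density of $\pi_J$ obeys the same bound. Hence
\begin{equation}\label{e:dom2}
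\bbP(\,\cdot\cap\cA)\le e^{CN}\,\bbP_*(\cdot),
\end{equation}
where under $\bbP_*$ the vector $x_1$ has density $p_*$ and is independent of $J$.

We run two further iterations with the same matrix. The first follows a tangent vector. Let $\cS_N$ be a $\frac12$-net of the unit sphere with at most $5^N$ points. For $u\in\cS_N$, put
\begin{equation}\label{e:w}
w_1=D_1u,\qquad w_{t+1}=D_{t+1}Jw_t,\qquad\text{so that }M_tu=Jw_t.
\end{equation}
The second restarts the network with new noise. Let $\xi^a_t$, $a,t\in\N$, be standard Gaussian vectors, independent of each other and of everything above. For $a\in\N$, a finite rational linear combination $m$ of the vectors $\phi(x_t)$, and a rational $\tau\ge\sigma^2$, put
\begin{equation}\label{e:restart}
y_1=Jm+\sqrt\tau\,\xi^a_1,\qquad y_{t+1}=J\phi(y_t)+\sigma\xi^a_{t+1}.
\end{equation}

Fix $u$. List the countably many vectors $\phi(x_t)$, $w_t$ and $\phi(y_t)$, for all restarts, as $f_1,f_2,\dots$. We choose the order, independently of $N$, so that $f_j$ is a function of $x_1$, $u$, the noise and $Jf_1,\dots,Jf_{j-1}$. Let $e_1,\dots,e_N$ be the Gram--Schmidt orthonormalization of this list. If $f_j$ lies in the span of $e_1,\dots,e_{j-1}$, we choose a new orthogonal unit vector $e_j$ by a fixed measurable rule. Put $e_j=0$ for $j>N$, and
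\[
\zeta_j=g^{-1}Je_j.
\]

The basic observation is that of \cite{B1,B2}. Under $\bbP_*$, condition on $x_1$, the noise and $\zeta_1,\dots,\zeta_{j-1}$. This determines $e_1,\dots,e_j$, while the restriction of $J$ to $\{e_1,\dots,e_{j-1}\}^\perp$ keeps its Gaussian law. Therefore $\zeta_1,\dots,\zeta_N$ are, under $\bbP_*$, i.i.d.\ standard Gaussian vectors independent of the noise.

List the noise vectors $(\xi_t)_{t\ge2}$ and $(\xi^a_t)$ as $\eta_1,\eta_2,\dots$. Let $R_i=((\zeta_{j,i})_j,(\eta_{j,i})_j)\in\R^\N\times\R^\N$ collect the variables of neuron $i$, and let $\gamma$ be the standard Gaussian product measure on this space.

\begin{lem}\label{l:ent}
Let $h$ be a function of finitely many coordinates with $\int e^h\rmd\gamma<\infty$. Almost surely,
\[
\limsup_{N\to\infty}\max_{u\in\cS_N}\frac1N\sum_{i=1}^Nh(R_i)\le\log\int e^h\rmd\gamma+C.
\]
\end{lem}
\begin{proof}
Fix $u$ and let $N$ be large. By Markov's inequality, the average exceeds $\log\int e^h\rmd\gamma+b$ with $\bbP_*$-probability at most $e^{-bN}$. Take $b$ large, and use \eqref{e:dom2}, a union bound over $\cS_N$ and the Borel--Cantelli lemma.
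\end{proof}

\subsection{Limit networks}
A \emph{limit network} is given by a realization of all the randomness, a sequence of points $u\in\cS_N$, and a free ultrafilter along which we take limits in $N$. We exclude one null set of realizations. It comes from countably many applications of Lemma~\ref{l:ent}, from Lemmas~\ref{l:close} and~\ref{l:J} below, and from requiring that $\cA$ holds for large $N$, that $\|x_1\|$ stays bounded and that $\|\eta_j\|\to1$ for each $j$. A limit network is a deterministic object.

Let $\cH$ be the Hilbert space of norm-bounded sequences $x=(x^N)$, $x^N\in\R^N$, with scalar product $\lim\langle x^N,y^N\rangle$, modulo null vectors. The matrices $J$ and $D_t$ act on $\cH$, with $\|J\|\le3g$ and $0\le D_t\le1$. Lipschitz functions act coordinatewise. Every $x\in\cH$ has a law $\cL(x)=\lim\cL(x^N)$ with finite second moment.

Part of the norm of $x$ may sit on $o(N)$ coordinates. To separate this part, let $\cH^\reg$ be the closure of the sequences with uniformly bounded entries, and let $\cH^\sing$ be the space of vectors with law $\delta_0$. These spaces are orthogonal. The truncations of $x$ at height $b$ converge as $b\to\infty$ to a vector $x^\reg\in\cH^\reg$, and $x^\sing=x-x^\reg$ has law $\delta_0$. Thus $\cH=\cH^\reg\oplus\cH^\sing$, each $D_t$ preserves both summands, and
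\begin{equation}\label{e:sing}
\|x^\sing\|^2\le\lim\frac1N\sum_i\big((x^N_i)^2-b\big)_+\qquad\text{for all }b>0.
\end{equation}

Let $\mu$ be the limit of $N^{-1}\sum_i\delta_{R_i}$. The map $h\mapsto(h(R_i))_i$, defined on bounded Lipschitz functions of finitely many coordinates, extends to an isometry. Through it we regard $L^2(\mu)$ as a subspace of $\cH^\reg$. The coordinate functions are $\zeta_j^\reg$ and $\eta_j^\reg$. If $x^\reg\in L^2(\mu)$ and $F$ is bounded and Lipschitz, then $F(x)=F(x^\reg)\in L^2(\mu)$.

Let $\cV\subset\cH$ be the closed span of the orthonormal vectors $e_j$. It contains every $f_j$. For $f=\sum_jc_je_j\in\cV$, we have $(Jf)^\reg=g\sum_jc_j\zeta_j^\reg\in L^2(\mu)$.

Random vectors $X_n$ on the probability space of $\mu$ converge \emph{stably} to $X$, defined on an extension of that space, if $(U,X_n)\to(U,X)$ in law for every random vector $U$ on the original space. The next lemma says that $J$ acts like an independent Gaussian matrix on weakly vanishing sequences in $\cV$.

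\begin{lem}\label{l:mix}
In a limit network, let $v_n^1,\dots,v_n^k\in\cV$ converge weakly to $v^1,\dots,v^k$. Suppose that the Gram matrix of the differences $v_n^i-v^i$ converges to $\Gamma$. Let $H_n$ be a tuple, of fixed length, of distinct variables $\eta_j^\reg$ whose indices tend to infinity with $n$. Then:
\begin{enumerate}
\item[(i)] $\big(((Jv_n^i)^\reg)_i,H_n\big)$ converges stably to $\big(((Jv^i)^\reg+gG_i)_i,H\big)$. Here $G\sim\cN(0,\Gamma)$ and the standard Gaussian vector $H$ are independent of each other and of the original space.
\item[(ii)] The squares of the variables $(Jv_n^i)^\reg$ are uniformly integrable under $\mu$.
\item[(iii)] $(Jv_n^i)^\sing\to(Jv^i)^\sing$ in norm.
\end{enumerate}
\end{lem}
\begin{proof}
Lemma~\ref{l:ent} gives $\int h\,\rmd\mu\le\log\int e^h\rmd\gamma+C$ for a countable family of bounded continuous functions of finitely many coordinates, and then for all such functions by approximation. By the Donsker--Varadhan formula, $\mu$ has a density $\rho$ with respect to $\gamma$, and $\int\rho\log\rho\,\rmd\gamma\le C$. In particular, a series $\sum_jc_j\zeta_j^\reg$ with $c\in\ell^2$ has the same limit under $\mu$ as under $\gamma$.

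Under $\gamma$, the vector $X_n=\big(((J(v_n^i-v^i))^\reg)_i,H_n\big)$ is jointly Gaussian with the coordinates. Its covariance tends to that of $(gG,H)$, and its covariance with each fixed coordinate tends to zero. Hence, for bounded continuous $F$,
\[
\int U F(X_n)\,\rmd\gamma\longrightarrow\EE F(gG,H)\int U\,\rmd\gamma.
\]
This holds first for bounded continuous $U$ that depend on finitely many coordinates, and then for all $U\in L^1(\gamma)$. Taking $U$ to be $\rho$ times a bounded function proves (i).

For (ii), let $X$ be standard Gaussian under $\gamma$, and let $b,b'>1$. The inequality $\rho z\le\rho\log\rho+e^z$ with $z=X^2/8$, followed by Cauchy--Schwarz, gives
\[
\int_{|X|>b}X^2\rmd\mu\le b'\int_{|X|>b}X^2\rmd\gamma+8\int_{\rho>b'}\rho\log\rho\,\rmd\gamma+C\gamma(\rho>b')^{1/2}.
\]
This bound does not depend on $X$. It vanishes as $b\to\infty$ and then $b'\to\infty$.

For (iii), apply Lemma~\ref{l:ent} to $h=\frac14\sum_{j\le r}(\zeta_j^2-b)_+$ with $r,b\in\N$. Letting $b\to\infty$ and using \eqref{e:sing} gives $\sum_{j\le r}\|\zeta_j^\sing\|^2\le4C$ for every $r$. So $f\mapsto(Jf)^\sing$ is a Hilbert--Schmidt operator on $\cV$, and in particular compact.
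\end{proof}

\section{Mean-field formula for the stationary state}\label{s:stat}
Lemma~\ref{l:mix} says nothing about the weak limits themselves, which represent what the network remembers forever. We show that they vanish. The main step is a first moment bound: if a time average of a restarted trajectory reproduces the vector from which it started, then its initial state is nearly Gaussian.

Let $\cV_0\subset\cV$ be the closed span of the vectors $\phi(x_t)$. In a limit network, \eqref{e:restart} makes sense for all $m\in\cV_0$ and all real $\tau\ge\sigma^2$. Each $y_t$ is norm-continuous in $(m,\tau)$, so we still have $\phi(y_t)\in\cV$.

\begin{lem}\label{l:close}
There is $c>0$ such that, outside a null set, the following holds in every limit network. Let $(y_t)$ be a restart with data $a\in\N$, $m\in\cV_0$ and $\tau\ge\sigma^2$. Let $I\subset\N$ be finite and nonempty, and put $\hat m=|I|^{-1}\sum_{t\in I}\phi(y_t)$. If $\epsilon\in(0,1)$ and $\|\hat m-m\|<c\epsilon^2$, then
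\[
d\big(\cL(y_1),\cN(0,\tau+g^2\|\hat m\|^2)\big)\le\epsilon.
\]
\end{lem}
It is essential that $c$ does not depend on $I$.
\begin{proof}
By continuity and separability, it suffices to treat rational $m,\tau,\epsilon$ and a single $1$-Lipschitz function $h$ with $|h|\le1$. We work at finite $N$. Let $L=\max I$, and regard $\hat m$ as a function of the path $y=(y_1,\dots,y_L)$. Let $\mathcal B$ be the set of paths with
\[
\Big|\frac1N\sum_ih(y_{1,i})-\EE h\big(\sqrt{\tau+g^2\|\hat m\|^2}\,Z\big)\Big|>\epsilon.
\]
By Borel--Cantelli, it is enough to show that the event
\begin{equation}\label{e:event}
\cA\cap\{\|\xi_1^a\|\le2\}\cap\{\|\hat m-m\|\le c\epsilon^2\}\cap\{y\in\mathcal B\}
\end{equation}
has exponentially small probability.

Write $n_\Sigma$ for the centered Gaussian density with covariance $\Sigma$, where a scalar stands for a multiple of the identity. Given $J$ and $m$, the path has density $n_\tau(y_1-Jm)\prod_{t=2}^Lp_J(y_{t-1},y_t)$. We compare it with
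\[
W_J(y)=n_\tau(y_1-J\hat m)\prod_{t=2}^Lp_J(y_{t-1},y_t),
\]
which does not involve $m$. On the event \eqref{e:event},
\[
\frac1N\log\frac{n_\tau(y_1-Jm)}{n_\tau(y_1-J\hat m)}\le\frac{12\sqrt\tau\,gc\epsilon^2+9g^2c^2\epsilon^4}{2\tau}\le\frac{\epsilon^2}{32},
\]
provided that $c$ is small in terms of $g$ and $\sigma$. The probability of \eqref{e:event} is therefore at most $e^{N\epsilon^2/32}\int_{\mathcal B}\E W_J(y)\,\rmd y$.

For fixed $y$, integration over the independent rows of $J$ gives
\[
\E W_J(y)=\prod_{i=1}^Nn_{\Sigma(y)}(y_{1,i},\dots,y_{L,i}),
\]
where
\[
\Sigma(y)=\diag(\tau,\sigma^2,\dots,\sigma^2)+g^2\,{\rm Gram}\big(\hat m,\phi(y_1),\dots,\phi(y_{L-1})\big).
\]
These matrices lie in a compact set of positive definite $L\times L$ matrices that does not depend on $N$. So for each $\delta\in(0,1)$ there is a finite set $\mathcal F$, independent of $N$, such that every $\Sigma(y)$ satisfies $(1-\delta)\Sigma'\le\Sigma(y)\le\Sigma'$ for some $\Sigma'\in\mathcal F$. For small $\delta$, this implies
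\[
n_{\Sigma(y)}\le(1-\delta)^{-L/2}n_{\Sigma'}\le e^{\epsilon^2/16}n_{\Sigma'},\qquad\big|\sqrt{\Sigma(y)_{11}}-\sqrt{\Sigma'_{11}}\big|\le\epsilon/2.
\]
Note that $\Sigma(y)_{11}=\tau+g^2\|\hat m\|^2$. Thus, for $y\in\mathcal B$, the average of the $h(y_{1,i})$ differs by more than $\epsilon/2$ from its mean under $n_{\Sigma'}^{\otimes N}$. Hoeffding's inequality yields
\[
\int_{\mathcal B}\E W_J(y)\,\rmd y\le2|\mathcal F|\,e^{N\epsilon^2/16}e^{-N\epsilon^2/8}.
\]
Hence \eqref{e:event} has probability at most $2|\mathcal F|e^{-N\epsilon^2/32}$.
\end{proof}

\begin{lem}\label{l:forget}
In every limit network there is a set $\cT\subset\N$ of density one such that, for each fixed $j\ge0$ and as $t\to\infty$ in $\cT$,
\[
\phi(x_{t+j})\to0\text{ weakly},\qquad\|\phi(x_{t+j})\|^2\to q,\qquad\cL(x_{t+j+1})\to\cN(0,K).
\]
\end{lem}
\begin{proof}
\emph{The dynamics of weak limits.} The set of pairs $(m,Q)\in\cV_0\times\R$ with $\|m\|^2\le Q\le1$ is compact and metrizable when $\cV_0$ carries the weak topology. It contains the points $P_t=(\phi(x_t),\|\phi(x_t)\|^2)$. Let $\Omega$ be the set of their limit points as $t\to\infty$.

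If $P_{t_n}\to(m,Q)$ with $t_n\to\infty$, then $\|\phi(x_{t_n})-m\|^2\to Q-\|m\|^2$. By Lemma~\ref{l:mix},
\begin{equation}\label{e:step}
x_{t_n+1}^\reg\to(Jm)^\reg+\sqrt\tau Z\quad\text{stably},\qquad\tau=\sigma^2+g^2(Q-\|m\|^2).
\end{equation}
Consequently $P_{t_n+1}$ converges to
\[
\Phi(m,Q)=\Big(\EE\phi\big((Jm)^\reg+\sqrt\tau Z\big),\ \int\EE\phi\big((Jm)^\reg+\sqrt\tau Z\big)^2\rmd\mu\Big).
\]
This is the analogue of the mean-field equations of M\'ezard and Sakellariou \cite{MeS}. The graph of $\Phi:\Omega\to\Omega$ is the set of limit points of $(P_t,P_{t+1})$. It is closed, so $\Phi$ is continuous.

Any limit point of $T^{-1}\sum_{t\le T}\delta_{(P_t,P_{t+1})}$ is carried by this graph and has equal marginals. Hence any limit point $\Pi$ of $T^{-1}\sum_{t\le T}\delta_{P_t}$ is a $\Phi$-invariant probability measure on $\Omega$. We claim that $\Pi=\delta_{(0,q)}$. The claim implies that $P_t\to(0,q)$ along a set of density one. The lemma then follows from $\Phi(0,q)=(0,q)$ and \eqref{e:step}.

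\emph{Recurrent points are Gaussian.} As $\cV_0$ is separable, its weak and norm topologies have the same Borel sets. By Poincar\'e's recurrence theorem, $\Pi$-almost every point $(m_0,Q_0)$ is recurrent for the \emph{norm} topology. Fix such a point. Write $(m_t,Q_t)=\Phi^t(m_0,Q_0)$, and let $\tau_t$ be the corresponding variances from \eqref{e:step}. Let $y_t^a$ be the restarts with data $(a,m_0,\tau_0)$. We show by induction on $L$ that, as $a\to\infty$,
\begin{equation}\label{e:ind}
\big((y_t^a)^\reg\big)_{t\le L}\to\big((Jm_{t-1})^\reg+\sqrt{\tau_{t-1}}\,Z_t\big)_{t\le L}\quad\text{stably},
\end{equation}
where the $Z_t$ are independent standard Gaussians, independent of the original space. The case $L=1$ is immediate from Lemma~\ref{l:mix}. If \eqref{e:ind} holds for $L$, then for $t,t'\le L$,
\begin{equation}\label{e:orth}
\begin{gathered}
\phi(y_t^a)\to m_t\quad\text{weakly},\\
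\langle\phi(y_t^a)-m_t,\phi(y_{t'}^a)-m_{t'}\rangle\to\delta_{tt'}(Q_t-\|m_t\|^2).
\end{gathered}
\end{equation}
Lemma~\ref{l:mix}, applied to these $L$ vectors and to $\xi_1^a,\dots,\xi_{L+1}^a$, gives \eqref{e:ind} for $L+1$.

Given $\delta>0$, choose a finite set $I$ of at least $\delta^{-2}$ times $t\ge1$ with $\|m_t-m_0\|\le\delta$. By \eqref{e:orth}, the averages $\hat m^a=|I|^{-1}\sum_{t\in I}\phi(y_t^a)$ satisfy $\limsup_a\|\hat m^a-m_0\|\le2\delta$. Apply Lemma~\ref{l:close}, and let $a\to\infty$ and then $\delta\to0$. We find that $(Jm_0)^\reg+\sqrt{\tau_0}Z$ has law $\cN(0,\tau_0+g^2\|m_0\|^2)$. Dividing characteristic functions shows that
\begin{equation}\label{e:gauss}
\cL(Jm_0)=\cN(0,g^2\|m_0\|^2).
\end{equation}

\emph{Proof of the claim.} By invariance, \eqref{e:gauss} holds along the whole orbit of $\Pi$-almost every point. Along such an orbit,
\[
Q_{t+1}=\EE\phi\big(\sqrt{\sigma^2+g^2Q_t}\,Z\big)^2.
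\]
This map of $[0,1]$ is continuous and increasing, with unique fixed point $q$. So $Q_t\to q$, and recurrence forces $Q_t=q$ for all $t$. It follows that $\|m_{t+1}\|^2=\EE\phi(X)\phi(X')$, where $X,X'$ are jointly Gaussian with law $\cN(0,K)$ and correlation $g^2\|m_t\|^2/K$. Since $\EE\phi(X)=0$, the Hermite expansion gives
\[
\|m_{t+1}\|^2\le\frac{g^2q}{K}\|m_t\|^2.
\]
As $g^2q<K$, recurrence forces $m_0=0$.
\end{proof}

To return to finite $N$, we use the covering argument known from proofs of the ergodic theorem \cite{KW}.

\begin{proof}[Proof of Theorem~\ref{t:stat}]
Let $\delta_t=d(\cL(x_t),\cN(0,K))\in[0,2]$, and fix $\epsilon>0$ and $T_0\in\N$. Call a time $r$ bad if $\delta_r+\dots+\delta_{r+t-1}>\epsilon t$ for all $1\le t\le T_0$. Let $B_{N,T_0}$ be the event that time $1$ is bad.

Suppose that, for every $T_0$, the event $B_{N,T_0}$ occurs for infinitely many $N$. Choose $N_1<N_2<\dots$ such that $B_{N_n,n}$ occurs, and a free ultrafilter that contains $\{N_1,N_2,\dots\}$. In the resulting limit network, all Ces\`aro means of $(\delta_t)$ are at least $\epsilon$. This contradicts Lemma~\ref{l:forget}, so the supposition has probability zero. Since the events decrease in $T_0$, Fatou's lemma gives
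\begin{equation}\label{e:bad}
\lim_{T_0\to\infty}\limsup_{N\to\infty}\bbP(B_{N,T_0})=0.
\end{equation}

Now cover $\{1,\dots,T\}$ from left to right. At a bad time take one step. At any other time take a block of length at most $T_0$ on which the mean of $\delta_t$ is at most $\epsilon$. This gives
\[
\sum_{t\le T}\delta_t\le\epsilon(T+T_0)+2\,\#\{r\le T:r\text{ is bad}\}.
\]
Taking expectations and letting $T\to\infty$, stationarity yields $\E\delta_1\le\epsilon+2\bbP(B_{N,T_0})$. The theorem follows from \eqref{e:bad}.
\end{proof}

\section{Real Ginibre ensemble}\label{s:Ginibre}
We need three properties of the matrix $J$. A vector is called $\delta$-sparse if it has at most $\delta N$ nonzero entries.

\begin{lem}\label{l:J}
Almost surely, the following hold.
\begin{enumerate}
\item[(i)] $\limsup_N\|J^k\|\le(k+1)g^k$ for every $k\ge1$.
\item[(ii)] For large $N$, every minor of $J$ has absolute value at least $e^{-CN}$.
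\item[(iii)] In every limit network, $J^k\cH^\sing\subset\cH^\reg$ for every $k\ge1$.
\end{enumerate}
\end{lem}
\begin{proof}
Assertion (i) is the theorem of Bai and Yin \cite{BY}.

A $k\times k$ minor $\Delta$ has absolute value distributed as $(g/\sqrt N)^k\prod_{j\le k}X_j$, where the $X_j^2$ are independent chi-square variables with $j$ degrees of freedom. Since $\E X_j^{-1/2}\le Cj^{-1/4}$, we get
\[
\E|\Delta|^{-1/2}\le C^k(N^k/k!)^{1/4}\le e^{CN}.
\]
There are at most $4^N$ minors, so Markov's inequality and Borel--Cantelli give (ii).

For (iii), fix unit vectors $v,v'$. By orthogonal invariance, $\E J^k$ is $N^{-1}\E\tr J^k=o(1)$ times the identity. On $\cA$, the function $J\mapsto\langle v',J^kv\rangle$ is $k(3g)^{k-1}$-Lipschitz in the Frobenius norm. Gaussian concentration for a Lipschitz extension therefore gives, for large $N$ and uniformly in $v,v'$,
\[
\bbP\big(\cA\cap\{|\langle v',J^kv\rangle|>\epsilon\}\big)\le2e^{-c_k\epsilon^2N}.
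\]
At any fixed resolution, the $\delta$-sparse unit vectors have a net of size $e^{b(\delta)N}$, where $b(\delta)\to0$ as $\delta\to0$. So there is $\delta>0$ such that, almost surely for large $N$, we have $|\langle v',J^kv\rangle|\le2\epsilon$ for all $\delta$-sparse unit vectors $v,v'$. For every $\delta$, each element of $\cH^\sing$ is a norm limit of $\delta$-sparse sequences, obtained by deleting its small entries. Hence $J^k\cH^\sing$ is orthogonal to $\cH^\sing$.
\end{proof}

\subsection{Free multiplicative convolution}
We refer to \cite{AGZ,NS} for background. Let $\kappa$ be a compactly supported probability measure on $[0,\infty)$ without an atom at zero. On $(-1,0)$, its $S$-transform is given by
\begin{equation}\label{e:S}
S_\kappa(-s)=\frac{(1-s)b}{s},\qquad\text{where $b>0$ solves }\int\frac{bx}{1+bx}\,\kappa(\rmd x)=s.
\end{equation}
This class of measures is closed under the free multiplicative convolution $\boxtimes$, and the $S$-transform is multiplicative.

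We use the law of large numbers of Tucci \cite{Tucci} and Haagerup and M\"oller \cite{HM}. It states that if $\kappa$ is not a point mass, then the image of $\kappa^{\boxtimes T}$ under $x\mapsto x^{1/T}$ converges weakly as $T\to\infty$. The limit gives mass $s$ to $(1/S_\kappa(-s),\infty)$, for each $s\in(0,1)$.

Let $\nu$ be the law of $\phi'(\sqrt KZ)^2$. Let ${\rm MP}$ be the limiting spectral law of $J^\top J$, whose $S$-transform is $1/(g^2(1+z))$. From now on, $\kappa={\rm MP}\boxtimes\nu$. With $b$ defined by \eqref{e:S} for the measure $\nu$, we have $1/S_\kappa(-s)=g^2s/b$. Comparison with \eqref{e:ell} shows that this number is $e^{2\ell(s)}$. Define $\ell_T(s)$ by letting $e^{2T\ell_T(s)}$ be the upper $s$-quantile of $\kappa^{\boxtimes T}$. Then
\begin{equation}\label{e:LLN}
\lim_{T\to\infty}\ell_T(s)=\ell(s),\qquad s\in(0,1).
\end{equation}

\begin{lem}\label{l:free}
For fixed $T$, the empirical spectral distribution of $M_T^\top M_T$ converges weakly in probability to $\kappa^{\boxtimes T}$ as $N\to\infty$.
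\end{lem}
\begin{proof}
First let the $D_t$ be deterministic diagonal matrices with entries in $[0,1]$. Put $F(J,D)=N^{-1}\tr(M_T^\top M_T)^p$ for some $p\in\N$. By Wick's formula, $\E F$ is a sum over the non-crossing pairings that match each letter $J$ with a letter $J^\top$, up to an error $O(1/N)$ that is uniform in $D$.

Read the word
\[
(D_1J^\top\cdots D_TJ^\top JD_T\cdots JD_1)^p
\]
as a walk that steps up at $J^\top$ and down at $J$. The letters that belong to the factor $JD_t$ and its transpose are exactly the steps between heights $t-1$ and $t$. Between two matched letters there are equally many steps up and down, so matched letters have the same index $t$. The sum is therefore unchanged if the $T$ factors $J$ in $M_T$ are replaced by independent copies. If the spectral laws of all the $D_t^2$ tend to $\nu$, asymptotic freeness now shows that $\E F$ tends to the $p$-th moment of $\kappa^{\boxtimes T}$.

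On $\cA$, the function $F$ is $O(1/N)$-Lipschitz in the entries of $\sqrt NJ$, with respect to the Euclidean norm. So a deviation of fixed size from $\E F$ occurs on $\cA$ with probability at most $e^{-c'N^2}$. On $\cA$, the function $F$ is also $O(1)$-Lipschitz in $D$ with respect to the maximum norm, and $[0,1]^{NT}$ has nets of size $e^{O(N)}$ in that norm. Hence $\sup_D|F(J,D)-\E F(J,D)|\to0$ in probability. We may therefore insert the random matrices $D_t=\diag(\phi'(x_t))$. By Theorem~\ref{t:stat}, the spectral laws of their squares tend to $\nu$ in probability.
\end{proof}

\section{Proof for the limit of the Lyapunov spectrum}\label{s:bulk}
For $1\le k\le N$, let $V_k(M)={\sf s}_1(M)\cdots{\sf s}_k(M)$, which is the norm of the $k$-th exterior power of $M$. Put
\[
a_T=\E[\log V_k(M_T)\mid J],\qquad\Lambda_k=\lambda_1+\dots+\lambda_k=\lim_{T\to\infty}a_T/T.
\]
The sequence $a_T$ is subadditive. We show that it is also superadditive up to an error of order $N$. The reason is that two noisy steps put any two subspaces in general position. This is quantified by a variant of Mahler's lower bound for a polynomial in terms of its coefficients.

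\begin{lem}\label{l:poly}
Let $d_1,\dots,d_n$ be independent copies of $\phi'(X)$, where $X\sim\cN(0,2\sigma^2)$. Let $P$ be a real polynomial that is affine in each variable and has a coefficient of absolute value $b>0$. Then $\E|P(d_1,\dots,d_n)|^{-1/8}\le C^nb^{-1/8}$.
\end{lem}
\begin{proof}
For small $r$, we have $|\phi''(x)|\ge cr^{3/4}$ on the set $r^{1/2}\le|x|\le\frac18\log(1/r)$. The variable $X$ falls outside this set with probability at most $Cr^{1/4}$. Since $\phi'$ is monotone on each half-line, it follows that $\sup_z\bbP(|d_1-z|\le r)\le Cr^{1/4}$. Hence $\sup_z\E|d_1-z|^{-1/8}\le C$. Treating the cases $|b_0|\ge2|b_1|$ and $|b_0|<2|b_1|$ separately, we obtain
\[
\E|b_0+b_1d_1|^{-1/8}\le C\max\{|b_0|,|b_1|\}^{-1/8}.
\]
Write $P=P_0+d_1P_1$ and integrate over $d_1$. Then apply induction to whichever of $P_0$ and $P_1$ contains the given coefficient.
\end{proof}

\begin{lem}\label{l:super}
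Suppose that $\|J\|\le3g$ and that $J$ satisfies the bound in Lemma~\ref{l:J}(ii). Then, for all $k$ and $T$,
\[
\frac{a_T-CN}{T+2}\le\Lambda_k\le\frac{a_T}T.
\]
\end{lem}
\begin{proof}
The upper bound is subadditivity. The lower bound follows by iterating the inequality
\begin{equation}\label{e:super}
a_{S+T+2}\ge a_S+a_T-CN,
\end{equation}
which we now prove. Write $M_{S+T+2}=M'JD_{S+2}JD_{S+1}M_S$. Here $M'$ depends on $x_{S+3},\dots,x_{S+T+2}$ and, given $J$, has the law of $M_T$. Let $U$ and $W$ be $N\times k$ matrices with Euclidean orthonormal columns. We take these columns to be the top right singular vectors of $M'$ for $U$, and the top left singular vectors of $M_S$ for $W$. Then
\begin{equation}\label{e:angle}
V_k(M_{S+T+2})\ge V_k(M')V_k(M_S)|P|,\qquad P=\det(U^\top JD_{S+2}JD_{S+1}W).
\end{equation}

By the Cauchy--Binet formula, $P$ is affine in each of the $2N$ diagonal entries of $D_{S+2}$ and $D_{S+1}$. Its coefficients are
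\[
\det\big((J^\top U)_{I'}\big)\det(J_{I'I})\det(W_I),\qquad|I|=|I'|=k,
\]
where a single index selects rows. The same formula gives
\[
\sum_I\det(W_I)^2=1,\qquad\sum_{I'}\det\big((J^\top U)_{I'}\big)^2\ge\frac{(\det J)^2}{\max\{1,\|J\|\}^{2N}}\ge e^{-CN}.
\]
Each sum has at most $2^N$ terms. Choose $I$ and $I'$ that give the largest terms. Since $|\det J_{I'I}|\ge e^{-CN}$, the polynomial $P$ has a coefficient of absolute value at least $e^{-CN}$, whatever $U$ and $W$ are.

Now use \eqref{e:dom} to replace the transition densities into $x_{S+1}$, $x_{S+2}$ and $x_{S+3}$ by $p_*$. This costs a factor $e^{CN}$. Under the new law, the coordinates of $x_{S+1}$ and $x_{S+2}$ are i.i.d.\ and independent of $(U,W)$. Lemma~\ref{l:poly} therefore gives $\E[|P|^{-1/8}\mid J]\le e^{CN}$ under the original law. By Jensen's inequality, $\E[\log|P|\mid J]\ge-CN$, and \eqref{e:super} follows from \eqref{e:angle}.
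\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:bulk}]
We may restrict to matrices $J$ as in Lemma~\ref{l:super}. Fix $0<s<s'<1$ and let $k=\lceil sN\rceil$. By \eqref{e:LLN}, $\ell_T(s')$ is finite for large $T$. For such $T$, Lemma~\ref{l:free} and the bound $\|M_T\|\le(3g)^T$ imply
\begin{equation}\label{e:fin}
\frac1N\log V_k(M_T)\longrightarrow T\int_0^s\ell_T(r)\,\rmd r\quad\text{in probability.}
\end{equation}
The left-hand side is at most $CT$. Since $\phi'(x)\ge e^{-2|x|}$, it is at least
\[
N^{-1}\log|\det M_T|-CT\ge-CT-2\sum_{t\le T}\|x_t\|.
\]
It is thus bounded in $L^2$, and $a_T/N$ converges in probability to the limit in \eqref{e:fin} as well.

Apply Lemma~\ref{l:super} and let $T\to\infty$. On $(0,s]$ we have $\ell_T(s)\le\ell_T\le\log(3g)$, so \eqref{e:LLN} and bounded convergence give
\[
\frac1N\Lambda_{\lceil sN\rceil}\longrightarrow\int_0^s\ell(r)\,\rmd r\quad\text{in probability.}
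\]
The exponents are ordered and $\ell$ is continuous. Difference quotients in $s$ therefore give $\lambda_{\lceil sN\rceil}\to\ell(s)$.

As $\lambda_1\le\log(3g)$, the left-hand side of \eqref{e:entropy} converges to $\int_0^1\max\{\ell(s),0\}\,\rmd s$. To evaluate this integral, put
\[
G(z)=\frac12\max_{s\ge0}\big\{\EE\log(1+se^{-2z}Y)-s\big\}.
\]
By \eqref{e:ell}, the maximizer $s(z)$ is $\ell^{-1}(z)$ for $z<\ell(0)$, and zero otherwise. Differentiating gives $G'(z)=-s(z)$, and $G$ vanishes for $z\ge\ell(0)$. Hence
\[
G(0)=\int_0^\infty s(z)\,\rmd z=\int_0^1\max\{\ell(s),0\}\,\rmd s.
\]
The last assertion of the theorem follows from $\ell(0)=\frac12\log\chi$.
\end{proof}

\section{Proof of Theorem~\ref{t:top}}\label{s:top}
We split the tangent vector \eqref{e:w} into its weak limit and a weakly vanishing remainder. The weak limit essentially evolves by $\EE\phi'(\sqrt KZ)\,J$, and the remainder grows at most at the mean-field rate.

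\begin{lem}\label{l:tangent}
In every limit network, $\limsup_{t\to\infty}t^{-1}\log\|w_t\|\le\frac12\log\chi$.
\end{lem}
\begin{proof}
We may assume that no $w_t$ vanishes. Let $\cT$ be as in Lemma~\ref{l:forget}. We first show that, for each $L\in\N$,
\begin{equation}\label{e:block}
\limsup_{t\to\infty,\ t\in\cT}\frac{\|w_{t+L}\|^2}{\|w_t\|^2}\le CL^7\chi^L.
\end{equation}
Take $t_n\to\infty$ in $\cT$, and put $v_j^n=w_{t_n+j}/\|w_{t_n}\|\in\cV$ for $0\le j\le L$. After passing to a subsequence, we may assume that
\[
v_j^n\to v_j\text{ weakly},\qquad\|v_j^n\|\to h_j,\qquad\|v_j^n-v_j\|\to r_j\le h_j,
\]
and that $\langle v_j^n,\phi(x_{t_n+j})\rangle$ converges. Note that $h_0=1$. Put $b_j=(Jv_j)^\sing$.

By Lemmas~\ref{l:mix} and~\ref{l:forget}, we have $(Jv_j^n)^\sing\to b_j$ in norm, and
\begin{equation}\label{e:pair}
\big(x_{t_n+j+1}^\reg,(Jv_j^n)^\reg\big)\to\big(\sqrt KZ,\ (Jv_j)^\reg+gr_jZ'\big)\quad\text{stably.}
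\end{equation}
The square of the second component is uniformly integrable. The pair $(Z,Z')$ is jointly Gaussian with standard marginals, possibly correlated, and independent of the original space.

Write $\Delta=\phi'(\sqrt KZ)$ and $\alpha=\EE\Delta$. Since $\phi'$ is even and decreasing in $|x|$,
\[
\EE\Delta Z'=\EE\Delta^2Z'=0,\qquad g^2\EE\Delta^2Z'^2\le g^2\EE\Delta^2=\chi,\qquad\alpha g\le\sqrt\chi.
\]
For the middle inequality, write $Z'$ as a multiple of $Z$ plus an independent Gaussian, and use that $\Delta^2$ and $Z^2$ are negatively correlated.

Now $v_{j+1}^n=D_{t_n+j+1}Jv_j^n$. By \eqref{e:pair}, its regular part converges weakly to $\alpha(Jv_j)^\reg$. On the singular part, we use that $D_t$ and $D_t-\alpha$ are contractions that preserve $\cH^\sing$. This gives
\begin{equation}\label{e:mean}
v_{j+1}=\alpha Jv_j+c_j,\qquad c_j\in\cH^\sing,\quad\|c_j\|\le\|b_j\|.
\end{equation}
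Taking the limit of the squared norms in the same way gives
\begin{equation}\label{e:var}
h_{j+1}^2\le\|(Jv_j)^\reg\|^2\,\EE\Delta^2+\chi r_j^2+\|b_j\|^2\le\chi h_j^2+9g^2\|v_j\|^2.
\end{equation}

By \eqref{e:mean},
\[
v_j=(\alpha J)^jv_0+\sum_{i<j}(\alpha J)^{j-1-i}c_i.
\]
After one more application of $J$, every term of the sum is regular by Lemma~\ref{l:J}(iii). Hence $b_j=(J(\alpha J)^jv_0)^\sing$. Lemma~\ref{l:J}(i) gives $\|(\alpha J)^j\|\le(j+1)\chi^{j/2}$, and therefore
\[
\|b_j\|\le3g(j+1)\chi^{j/2},\qquad\|v_j\|\le C(j+1)^3\chi^{j/2}.
\]
Inserting this into \eqref{e:var} yields $h_L^2\le CL^7\chi^L$, which proves \eqref{e:block}.

For every $t$ we have $\|w_{t+1}\|\le3g\|w_t\|$. By telescoping, for fixed $L$ and as $T\to\infty$,
\[
L\log\|w_{T+L}\|\le\sum_{t=1}^T\log\frac{\|w_{t+L}\|}{\|w_t\|}+O(1)\le\frac T2\log(CL^7\chi^L)+o(T).
\]
The second step uses \eqref{e:block} and the fact that $\cT$ has density one. Divide by $LT$, and let $T\to\infty$ and then $L\to\infty$.
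\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:top}]
The lower bound follows from $\lambda_1\ge\lambda_{\lceil sN\rceil}$ and Theorem~\ref{t:bulk}, by letting $s\downarrow0$.

For the upper bound, fix $\theta>\sqrt\chi$ and $T_0\in\N$. Now call a time $r$ bad if there is $u\in\cS_N$ such that
\[
\|JD_{r+t-1}\cdots JD_ru\|>\tfrac12\theta^t\qquad\text{for all }1\le t\le T_0.
\]
Let $B_{N,T_0}$ be the event that time $1$ is bad. Suppose that $B_{N_n,n}$ occurs along some sequence $N_n\to\infty$. The corresponding points $u$ then define a limit network in which $\|Jw_t\|\ge\frac12\theta^t$ for all $t$. This contradicts Lemma~\ref{l:tangent}. Hence \eqref{e:bad} holds for these events too.

Work on $\cA$, fix $T$, and put
\[
F_r=\log\|JD_T\cdots JD_r\|-(T-r+1)\log\theta,\qquad F_{T+1}=0.
\]
For every $r\le T$ we have $F_r\le F_{r+1}+C$. Any matrix $M$ satisfies $\|M\|\le2\max_{u\in\cS_N}\|Mu\|$. So if $r\le T-T_0$ is not bad, then $F_r\le F_{r+t}$ for some $1\le t\le T_0$. Following these inequalities from $r=1$ gives
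\[
F_1\le C\,\#\{r\le T:r\text{ is bad}\}+CT_0.
\]
Divide by $T$ and apply the ergodic theorem. On $\cA$ we obtain
\[
\lambda_1(J)\le\log\theta+C\,\bbP(B_{N,T_0}\mid J).
\]
By \eqref{e:bad}, the last term tends to zero in probability as $N\to\infty$ followed by $T_0\to\infty$. Since $\theta>\sqrt\chi$ was arbitrary, the proof is complete.
\end{proof}

\end{document}
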